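\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=30truemm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\AI}{AI}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\mult}{mult}
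\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\Sz}{Sz}

\begin{document}

\title[Automorphic factorization and zeros of high order]{Automorphic Factorization of Dedekind Zeta Functions and Zeros of High Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11R42; Secondary: 11F70, 20C15}

\begin{abstract}
Let $L/K$ be a Galois extension of number fields with solvable group $G$. We prove that $\zeta_L(s)=\prod_{\chi\in\Irr(G)}L(s,\pi_\chi)^{\chi(1)}$ for distinct cuspidal representations $\pi_\chi$ of $\GL_{\chi(1)}(\A_K)$. Hence, if $G$ has an irreducible character of degree $m$, then $\zeta_L(s)$ has $\gg T\log T$ distinct zeros of multiplicity at least $m$ up to height $T$. The same holds for the $L$-function of the base change to $L$ of any cuspidal representation of $\GL_n(\A_K)$. For non-solvable $G$ we obtain weaker bounds for $\zeta_L(s)$, which tend to infinity with $m$.
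\end{abstract}

\maketitle

\section{Introduction}

Multiple zeros of $L$-functions are expected to have an algebraic cause. The basic example comes from a Galois extension $L/K$ of number fields with group $G$, for which
\begin{equation}\label{eq:artin}
\zeta_L(s)=\prod_{\chi\in\Irr(G)}L(s,\chi,L/K)^{\chi(1)}.
\end{equation}
If the factors have no poles in the critical strip, a character of degree $m$ produces infinitely many nontrivial zeros of order at least $m$. In response to a question of Browkin \cite{Bro}, Hu, Kaneko, Martin and Schildkraut \cite{HKMS} obtained this conclusion for $m\le3$ without any hypothesis on poles; the case $m=2$ also follows from a theorem of Stark \cite{Sta}. The statement for all $m$ is \cite[Conjecture 6.2]{HKMS}.

Very recently Liu \cite{Liu} posted proofs of Artin's holomorphy conjecture, which build on preprints of OpenAI. He also reports an announcement by Alp\"oge and a proof by Chen. These results, which we neither use nor verify, imply the conjecture just mentioned.

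The same multiplicities should occur far beyond Artin $L$-functions. Suppose that $G$ is solvable. A cuspidal representation $\tau$ of $\GL_n(\A_K)$ then has a base change $\tau_L$ to $L$ \cite{AC}, and $L(s,\tau_L)=\zeta_L(s)$ when $\tau$ is the trivial character. The analogue of \eqref{eq:artin} involves the twists $L(s,\tau\otimes\chi)$, which to our knowledge are not even known to be meromorphic in general. Our main result gives the predicted multiplicities for every $\tau$ and every $m$. A nontrivial zero means a zero of the completed $L$-function, and implied constants may depend on $L$ and $\tau$.

\begin{theorem}\label{thm:main}
Let $L/K$ be a Galois extension of number fields with solvable group $G$, and let $\tau$ be a unitary cuspidal representation of $\GL_n(\A_K)$. Suppose that $G$ has an irreducible character of degree at least $m$. Among the nontrivial zeros $\rho$ of $L(s,\tau_L)$ with $|\Im\rho|\le T$, consider those of multiplicity at least $m$. As $T\to\infty$,
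\begin{enumerate}
\item the number of distinct such zeros is $\gg T\log T$;
\item when zeros are counted with multiplicity, their proportion is at least
\[
\frac1{|G|}\sum_{\chi\in\Irr(G),\ \chi(1)\ge m}\chi(1)^2+o(1).
\]
\end{enumerate}
In particular, both statements hold for $\zeta_L(s)$.
\end{theorem}

The theorem applies, for instance, to Maass forms and to elliptic curves over $\Q$. The order of magnitude in (a) is optimal. For $K=\Q$ and trivial $\tau$, so is the constant in (b), provided that the zeros of irreducible Artin $L$-functions away from $s=\frac12$ are simple and pairwise distinct, as expected.

We deduce Theorem~\ref{thm:main} from an automorphic substitute for \eqref{eq:artin}. The work of Arthur and Clozel expresses $\zeta_L(s)$ as some product of cuspidal $L$-functions over $K$. Murty \cite{Mur} identified these with the Artin factors under Selberg's orthonormality conjecture. Unconditionally this is the strong Artin conjecture for solvable groups; see \cite{WanJ} and \cite[Part IV]{Liu} for recent special cases. We determine the ranks and exponents of the cuspidal factors for all solvable groups over all number fields.

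\begin{theorem}\label{thm:factor}
Let $L/K$ be a Galois extension of number fields with solvable group $G$. For every $d$, the number of cuspidal representations of $\GL_d(\A_K)$ whose base change to $L$ is $1\boxplus\dots\boxplus1$ equals the number of $\chi\in\Irr(G)$ of degree $d$. If $\chi\mapsto\pi_\chi$ is a resulting bijection, then for every unitary cuspidal $\tau$ over $K$,
\begin{equation}\label{eq:factor}
L(s,\tau_L)=\prod_{\chi\in\Irr(G)}L(s,\tau\times\pi_\chi)^{\chi(1)}.
\end{equation}
\end{theorem}

The proof develops Clifford theory for automorphic representations, starting from the solvable descent theorem of Clozel and Rajan \cite{CR}. The difficulty is that Clifford theory passes to stabilizers and Sylow subgroups, and base change to their fixed fields is not available. We get around this with a variant of the converse theorem of Cogdell and Piatetski-Shapiro \cite{CPS94} that needs twists of only one rank.

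Combining Theorem~\ref{thm:main} with the reduction to minimal simple groups in \cite{HKMS}, we also obtain a result for all Galois groups.

\begin{theorem}\label{thm:general}
Let $L/K$ be any Galois extension of number fields whose group has an irreducible character of degree $m$. Then $\zeta_L(s)$ has $\gg T\log T$ distinct nontrivial zeros up to height $T$ of multiplicity at least $\min(m,5)$. For $m\ge6$, the same holds with multiplicity at least $m^{c/\log\log m}$, where $c>0$ is absolute.
\end{theorem}

Artin holomorphy, together with Lemma~\ref{lem:distinct} below, would supersede Theorem~\ref{thm:general} and reprove Theorem~\ref{thm:main} for trivial $\tau$. It is not known to yield Theorem~\ref{thm:factor}, or Theorem~\ref{thm:main} for general $\tau$.

\section{Preliminaries}

Cuspidal representations are unitary unless we say otherwise. We write $\rec(\pi_v)$ for the local Langlands parameter of $\pi_v$, a semisimple representation of the Weil group (times $\SL_2(\C)$ if $v$ is finite). The correspondence preserves $L$- and $\varepsilon$-factors of pairs \cite{HT}. A completed $L$-function $\Lambda(s,\pi\times\pi')$ is \emph{nice} if it and its dual are entire, are bounded in vertical strips, and satisfy
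$\Lambda(s,\pi\times\pi')=\varepsilon(s,\pi\times\pi')\Lambda(1-s,\tilde\pi\times\tilde\pi')$.

\begin{definition}
For a number field $F$, let $\cA(F)$ be the set of isobaric sums of cuspidal representations of the groups $\GL_n(\A_F)$. We write these sums additively, and let $\langle\ ,\ \rangle$ be the pairing for which the cuspidal representations are orthonormal. If $X$ is an element of $\cA(F)$ or an Artin representation, $\mult(X)$ is the multiset of multiplicities of its cuspidal or irreducible constituents.
\end{definition}

\begin{lemma}[{see \cite{JS} and \cite[Lecture 9]{Cog}}]\label{lem:RS}
The following hold over any number field $F$.
\begin{enumerate}
\item Two isobaric sums of cuspidal representations, unitary or not, that agree at almost all places have the same constituents with the same multiplicities.
\item For $\pi,\pi'\in\cA(F)$, the order of the pole of $L(s,\pi\times\tilde\pi')$ at $s=1$ is $\langle\pi,\pi'\rangle$.
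\item For cuspidal $\pi,\pi'$, the function $\Lambda(s,\pi\times\pi')$ is holomorphic in $0<\Re s<1$. It is nice if the ranks of $\pi$ and $\pi'$ differ.
\end{enumerate}
\end{lemma}

\begin{lemma}[{Arthur--Clozel \cite[Chapter 3]{AC}; see also \cite{Hen}, \cite[Lemma VII.2.6]{HT}}]\label{lem:AC}
Let $E/F$ be a tower of cyclic extensions of prime degree. There are maps $\pi\mapsto\pi_E$ from $\cA(F)$ to $\cA(E)$ and $\AI_{E/F}$ from $\cA(E)$ to $\cA(F)$ which act on local parameters, at every place, by restriction and by induction respectively.
\end{lemma}

By Lemma~\ref{lem:RS}(a), identities between these maps can be checked place by place. Thus transitivity, the projection formula and Mackey's formula hold as for group representations. We also have
\begin{equation}\label{eq:frob}
L(s,\AI_{E/F}(\Pi)\times\pi)=L(s,\Pi\times\pi_E),\qquad
\langle\AI_{E/F}(\Pi),\pi\rangle=\langle\Pi,\pi_E\rangle.
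\end{equation}
We say that $\Pi$ \emph{descends} to $F$ if $\Pi=\pi_E$ for some $\pi\in\cA(F)$.

For the rest of this section and in Section~\ref{sec:factor}, $E/F$ is a Galois extension with solvable group $Q$. For $H\le Q$ put $\cA(H)=\cA(E^H)$ and $\Gamma_H=\Gal(\overline F/E^H)$; in particular $\cA(1)=\cA(E)$. When $H$ is subnormal in $H'$, we denote the maps of Lemma~\ref{lem:AC} between $\cA(H')$ and $\cA(H)$ by $\Res_H$ and $\Ind_H^{H'}$. We use the same symbols for Artin representations of the groups $\Gamma_H$, and identify linear characters of $\Gamma_H$ with Hecke characters of finite order.

Some tensor products are available. Let $P\le Q$ be a $p$-group, and let $\omega$ be an irreducible Artin representation of $\Gamma_P$ that is scalar on $\Gamma_1$. Its image is nilpotent, so $\omega=\Ind_H^P\lambda$ for some $H\le P$ and some linear character $\lambda$. In particular $\dim\omega$ is a power of $p$. Since $H$ is subnormal in $P$, for $\pi\in\cA(P)$ we may define
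\begin{equation}\label{eq:tensor}
\pi\otimes\omega\coloneqq\Ind_H^P(\Res_H\pi\otimes\lambda)\in\cA(P).
\end{equation}
Its local parameters are the tensor products of those of $\pi$ and $\omega$.

Now let $N\lhd H\le Q$. An $H$-invariant irreducible Artin representation $\omega$ of $\Gamma_N$ has an obstruction class $c_{H/N}(\omega)\in H^2(H/N,\C^\times)$. For a finite group $J$ and $c\in H^2(J,\C^\times)$, let $\Deg(J,c)$ be the multiset of dimensions of the simple modules of the group algebra of $J$ twisted by $c$.

\begin{lemma}\label{lem:clifford}
With this notation, the following hold.
\begin{enumerate}
\item The class $c_{H/N}(\omega)$ is trivial if and only if $\omega$ extends to $\Gamma_H$. Moreover $c(\det\omega)=c(\omega)^{\dim\omega}$, and $c(\omega\otimes\mu)=c(\omega)c(\mu)$ for every $H$-invariant linear character $\mu$ of $\Gamma_N$.
\item If $N'\lhd H'$ with $N'\le N$ and $H'\le H$, then $c_{H'/N'}(\Res_{N'}\mu)$ is the pullback of $c_{H/N}(\mu)$.
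\item If an irreducible Artin representation $\omega$ of $\Gamma_N$ has stabilizer $J$ in $H$, then $\mult(\Ind_N^H\omega)=\Deg(J/N,c_{J/N}(\omega))$.
\item Every element of $H^2(H/N,\C^\times)$ equals $c_{H/N}(\mu)$ for some $H$-invariant linear character $\mu$ of $\Gamma_N$.
\end{enumerate}
\end{lemma}

Parts (a)--(c) are classical Clifford theory \cite[Chapters 6 and 11]{Isa}. Part (d) follows from the inflation--restriction sequence and Tate's theorem $H^2(\Gamma_H,\C^\times)=0$ \cite[\S6]{Ser}.

\begin{lemma}[{Clozel--Rajan \cite[Theorem 3]{CR}}]\label{lem:CR}
Let $\Pi\in\cA(E)$ be cuspidal and $Q$-invariant. Then $\Pi=\pi_E\otimes\psi$ for a cuspidal $\pi$ over $F$ and a $Q$-invariant Hecke character $\psi$ of $E$. The character $\psi$ is unique up to base changes of Hecke characters of $F$.
\end{lemma}

One can take $\psi$ of finite order. Indeed, the obstruction to extending $\psi$ to the Weil group of $F$ lies in $H^2(Q,\C^\times)$. By Lemma~\ref{lem:clifford}(d), some invariant $\psi_0$ of finite order has the same obstruction. Then $\psi/\psi_0$ is a base change, and can be absorbed into $\pi$.

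\begin{definition}
In the situation of Lemma~\ref{lem:CR}, put $c_Q(\Pi)=c_Q(\psi)$. Applying this to $E^N/E^H$ defines $c_{H/N}(\Pi)$ for each $H$-invariant cuspidal $\Pi\in\cA(N)$.
\end{definition}

This class is trivial exactly when $\Pi$ descends to $E^H$, and $c(\Pi\otimes\mu)=c(\Pi)c(\mu)$ for invariant linear $\mu$. Note that the definition gives no relation between $c_Q(\Pi)$ and $c_H(\Pi)$ unless $H$ is subnormal in $Q$.

\section{A Converse Theorem}

Let $r\ge3$, and let $\Xi=\bigotimes_v\Xi_v$ be an irreducible admissible representation of $\GL_r(\A_F)$. Assume that each $\Xi_v$ is generic, that the central character is trivial on $F^\times$, and that the Euler product $L(s,\Xi)$ converges absolutely in some half-plane.

\begin{theorem}\label{thm:converse}
Fix a finite place $u$ of $F$. Suppose that $\Lambda(s,\Xi\times\tau)$ is nice for every cuspidal representation $\tau$ of $\GL_{r-1}(\A_F)$ with $\tau_u$ supercuspidal. Then $\Xi$ agrees at almost all places with an isobaric sum of cuspidal representations, not necessarily unitary.
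\end{theorem}

We take the analytic part of the proof from Cogdell and Piatetski-Shapiro. Let $M\subset\GL_r$ be the group of matrices with last row $(0,\dots,0,1)$, and let $N_r$ be the upper unitriangular group. Embed $\GL_{r-1}$ in the upper left corner, and put $Y=\GL_{r-1}(F)\backslash\GL_{r-1}(\A_F)^1$, where the superscript means $|\det|=1$. A smooth vector $\xi$ of $\Xi$ has a Whittaker function $W_\xi$, relative to a fixed nontrivial character of $F\backslash\A_F$.

\begin{lemma}[Cogdell--Piatetski-Shapiro]\label{lem:CPS}
There are $\GL_r(\A_F)$-equivariant linear maps $\xi\mapsto U_\xi$ and $\xi\mapsto V_\xi$ into smooth functions on $\GL_r(\A_F)$ with the following properties.
\begin{enumerate}
\item The function $U_\xi(g)=\sum_{\gamma\in N_r(F)\backslash M(F)}W_\xi(\gamma g)$ is left invariant under $M(F)$, has moderate growth, and has Whittaker coefficient $W_\xi$. The function $V_\xi$ is left invariant under the transpose ${}^tM(F)$.
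\item Both functions are rapidly decreasing on $Y$.
\item Let $\tau$ be cuspidal on $\GL_{r-1}(\A_F)$. If $\Lambda(s,\Xi\times\tau')$ is nice for all twists $\tau'$ of $\tau$ by unitary Hecke characters, then $U_\xi-V_\xi$ is orthogonal on $Y$ to the cusp forms in $\tau$.
\end{enumerate}
\end{lemma}

These facts are established in the proof of \cite[Theorem 1]{CPS94}; see also \cite[Lecture 10]{Cog}, and see \cite[\S12]{JPSS} and \cite{CPS09} for the growth estimates. Twists of smaller rank enter that proof only to handle the noncuspidal spectrum of $Y$. We remove this spectrum with a supercuspidal test function, as in the simple trace formula of Deligne and Kazhdan. We then use weak approximation, as in \cite[Theorem 2]{CPS94}.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Choose a unitary supercuspidal representation $\sigma$ of $\GL_{r-1}(F_u)$ and a vector $x\ne0$ in it. Let $f(h)=\overline{\langle\sigma(h)x,x\rangle}$ if $|\det h|_u=1$, and $f(h)=0$ otherwise. Then $f$ has compact support and $f(h^{-1})=\overline{f(h)}$. Moreover,
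\begin{equation}\label{eq:cusp}
\int_{R(F_u)}f(anb)\,dn=0
\end{equation}
for all $a,b$ and every unipotent radical $R$ of a proper parabolic subgroup. In particular $f$ annihilates every irreducible representation that is not supercuspidal.

We have $\sigma(f)x\neq0$ because $\langle\sigma(f)x,x\rangle>0$. Replacing $x$ by $\sigma(g)x$ replaces $\sigma(f)x$ by its translate under $g$. Since $\sigma$ is generic, we may therefore assume that its Whittaker functional is nonzero on $\sigma(f)x$. This says that $\int f(h)W_x(h)\,dh\ne0$, where $W_x$ is the Whittaker function of $x$.

By Gelfand and Kazhdan \cite{GK}, the Whittaker functions of $\Xi_u$, restricted to $\GL_{r-1}(F_u)$, include all smooth Whittaker functions with compact support modulo $N_{r-1}(F_u)$. So we can choose $\xi_u^0\in\Xi_u$ with $W_{\xi_u^0}=W_x$ on the support of $f$. Put $\xi_u=\Xi_u(f)\xi_u^0$. Then $W_{\xi_u}(1)\neq0$.

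Let $\xi^u$ be any smooth vector of $\bigotimes_{v\ne u}\Xi_v$, and let $\xi=\xi_u\otimes\xi^u$. The function $\Delta=(U_\xi-V_\xi)|_Y$ is obtained by applying $f$ to a rapidly decreasing function on $Y$. By \eqref{eq:cusp} its constant terms vanish, so it lies in the cuspidal part of $L^2(Y)$. As $f$ is self-adjoint, $\Delta$ is orthogonal to every cuspidal $\tau$ with $\tau_u$ not supercuspidal. It is orthogonal to the remaining $\tau$ by Lemma~\ref{lem:CPS}(c). Thus $\Delta=0$, and so $U_\xi(1)=V_\xi(1)$.

Let $K_u$ be a principal congruence subgroup of $\GL_r(F_u)$, of positive level, that fixes $\xi_u$. Put $G'=K_u\times\GL_r(\A_F^u)$, where $\A_F^u$ denotes the adeles away from $u$. Since $\xi^u$ was arbitrary, $U_\xi=V_\xi$ on $G'$. Each element of $\GL_r(F)\cap G'$ factors, in blocks of sizes $r-1$ and $1$, as
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}
=z\begin{pmatrix}1&0\\ca^{-1}&1\end{pmatrix}
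\begin{pmatrix}z^{-1}a&z^{-1}b\\0&1\end{pmatrix},
\qquad z=d-ca^{-1}b.
\]
The three factors lie in $G'$, and they belong to $F^\times$, ${}^tM(F)$ and $M(F)$ respectively. Hence $U_\xi|_{G'}$ is left invariant under $\GL_r(F)\cap G'$. Weak approximation gives $\GL_r(\A_F)=\GL_r(F)G'$, so $U_\xi|_{G'}$ extends uniquely to a function $\Phi$ on $\GL_r(F)\backslash\GL_r(\A_F)$. The map $\xi^u\mapsto\Phi$ is $\GL_r(\A_F^u)$-equivariant.

Now take $\xi^u$ finite under a maximal compact subgroup, with $W_\xi(1)\ne0$. Then $\Phi$ is an automorphic form. It is nonzero, for otherwise $U_\xi$ would vanish on $N_r(F)(N_r(\A_F)\cap G')=N_r(\A_F)$, forcing $W_\xi(1)=0$. At almost all places $\Phi$ has the Hecke eigenvalues of $\Xi$, so some irreducible automorphic representation agrees with $\Xi$ almost everywhere. By \cite{Lan}, that representation is a subquotient of one induced from cuspidal representations, and their isobaric sum is the one required.
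\end{proof}

\section{Proof of Theorem~\ref{thm:factor}}\label{sec:factor}

Although we cannot induce from an arbitrary $p$-subgroup of $Q$, the converse theorem shows that divisibility by $p$ behaves as if we could.

\begin{lemma}\label{lem:div}
Let $P\le Q$ be a $p$-group and let $\Pi\in\cA(E)$. If $\Ind_1^P\Pi=p\eta$ for some $\eta\in\cA(P)$, then every multiplicity in $\Ind_1^Q\Pi$ is divisible by $p$.
\end{lemma}

\begin{proof}
Put $F'=E^P$. For each place $v$ of $F$ define
\[
\phi_v=\bigoplus_{w\mid v}\Ind_{F'_w/F_v}\rec(\eta_w).
\]
The sum of $p$ copies of $\phi_v$ is the parameter of $\Ind_1^Q\Pi$ at $v$. Choose $k\ge3$ so that $r=\dim\phi_v+k$ is divisible by $p$, and let $\Xi_v$ have parameter $\phi_v\oplus1^{\oplus k}$.

Each $\eta_w$ is unitary and generic, so its parameter is a sum of tempered parameters twisted by $|\cdot|^t$ with $|t|<\frac12$. Induction preserves this property. Hence $\Xi_v$ is generic, and the Euler product of $\Xi=\bigotimes_v\Xi_v$ converges in a half-plane. By the formula for the determinant of an induced representation, the central character of $\Xi$ is the restriction to $\A_F^\times$ of that of $\eta$, times a Hecke character of order at most $2$. It is therefore trivial on $F^\times$.

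Fix a finite place $u$ that splits completely in $E$. Let $\tau$ be cuspidal on $\GL_{r-1}(\A_F)$ with $\tau_u$ supercuspidal. Then $\tau_E$ has a supercuspidal component, so it is cuspidal. Apply Lemma~\ref{lem:CR} to $E/F'$ and $\tau_E$. Comparing central characters shows that $\psi^{r-1}$ is a base change from $F'$, so $c_P(\tau_E)^{r-1}=1$. As $r-1$ is prime to $p$, we get $c_P(\tau_E)=1$. Thus $\tau_E=\tau'_E$ for some cuspidal $\tau'$ over $F'$.

We do not know that $\rec(\tau'_w)$ is the restriction of $\rec(\tau_v)$. However, the two become isomorphic after tensoring with $\rec(\eta_w)$. Indeed, with $y$ running over the places of $E$ above $w$, the projection formula gives
\[
\bigl(\rec(\eta_w)\otimes\rec(\tau'_w)\bigr)^{\oplus p}
\cong\bigoplus_{y\mid w}\Ind_{E_y/F'_w}\bigl(\rec(\Pi_y)\otimes\rec(\tau_{E,y})\bigr)
\cong\bigl(\rec(\eta_w)\otimes\rec(\tau_v)|_{F'_w}\bigr)^{\oplus p},
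\]
and we may cancel $p$ by semisimplicity. Therefore, at every place $v$,
\[
\phi_v\otimes\rec(\tau_v)\cong\bigoplus_{w\mid v}\Ind_{F'_w/F_v}\bigl(\rec(\eta_w)\otimes\rec(\tau'_w)\bigr).
\]
It follows that
\[
\Lambda(s,\Xi\times\tau)=\Lambda(s,\eta\times\tau')\Lambda(s,\tau)^k.
\]
The same identity holds for the duals. It also holds for the global $\varepsilon$-factors, since the local Langlands $\lambda$-constants of $F'/F$ have product $1$. The rank $r-1$ of $\tau$ and $\tau'$ exceeds the rank of $\eta$, and in particular exceeds $1$. So $\Lambda(s,\Xi\times\tau)$ is nice by Lemma~\ref{lem:RS}(c).

By Theorem~\ref{thm:converse}, $\Xi$ agrees almost everywhere with an isobaric sum $\Xi'$. Lemma~\ref{lem:RS}(a) now gives $p\,\Xi'=\Ind_1^Q\Pi+pk\cdot1$, which proves the lemma.
\end{proof}

\begin{corollary}\label{cor:descent}
Let $\Pi\in\cA(E)$ be cuspidal and fixed by a $p$-subgroup $P\le Q$. If $\langle\sigma_E,\Pi\rangle$ is prime to $p$ for some $\sigma\in\cA(F)$, then $\Pi$ descends to $E^P$. In particular, if $\Pi$ descends to $F$, then it descends to $E^P$.
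\end{corollary}

\begin{proof}
Write $\Pi=\pi_E\otimes\psi$ with $\pi\in\cA(P)$ and $\psi$ a $P$-invariant character of finite order. Then $\Ind_1^P\psi=\sum_\omega(\dim\omega)\,\omega$, where each $\omega$ is irreducible and scalar on $\Gamma_1$. Suppose that $\Pi$ does not descend to $E^P$. Then $\psi$ does not extend to $\Gamma_P$, so every $\dim\omega$ is divisible by $p$. By \eqref{eq:tensor},
\[
\Ind_1^P\Pi=\sum_\omega(\dim\omega)\,\pi\otimes\omega
\]
is divisible by $p$ in $\cA(P)$. Lemma~\ref{lem:div} shows that $p$ divides $\langle\sigma,\Ind_1^Q\Pi\rangle=\langle\sigma_E,\Pi\rangle$, a contradiction.
\end{proof}

We can now prove the automorphic counterpart of Lemma~\ref{lem:clifford}(c).

\begin{theorem}\label{thm:clifford}
Let $E/F$ be Galois with solvable group $Q$, and let $\Pi\in\cA(E)$ be cuspidal with stabilizer $I\le Q$. Then $\mult(\Ind_1^Q\Pi)=\Deg(I,c_I(\Pi))$.
\end{theorem}

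\begin{proof}
We use induction on $|Q|$, the case $Q=1$ being clear. Write $\Pi=\Res_1\pi\otimes\psi$, with $\pi\in\cA(I)$ and $\psi$ an $I$-invariant character of finite order. By Lemma~\ref{lem:clifford}(c), we must show that
$\mult(\Ind_1^Q\Pi)=\mult(\Ind_1^I\psi)$.

\emph{Step 1: reduction to an equality of classes.}
Let $A$ be a minimal normal subgroup of $Q$. It is an abelian $q$-group for some prime $q$. Put $B=A\cap I$, and write $\Ind_1^B\psi=\sum_{\omega\in\Omega}e_\omega\omega$ with the $\omega$ distinct and irreducible. Each $\omega$ restricts to the scalar $\psi$ on $\Gamma_1$, and $e_\omega=\dim\omega$ is a power of $q$. Using \eqref{eq:tensor}, define
\[
\Sigma_\omega=\Ind_B^A(\Res_B\pi\otimes\omega)\in\cA(A).
\]
Then $\Ind_1^A\Pi=\sum_\omega e_\omega\Sigma_\omega$. By \eqref{eq:frob} and Mackey's formula,
\[
\langle\Ind_1^A\Pi,\Ind_1^A\Pi\rangle=|B|=\sum_\omega e_\omega^2.
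\]
This forces the $\Sigma_\omega$ to be cuspidal and distinct. Mackey's formula also gives
\begin{equation}\label{eq:res}
\Res_1\Sigma_\omega=e_\omega\sum_{a\in A/B}{}^a\Pi.
\end{equation}

For $g\in I$ we have ${}^g\Sigma_\omega=\Sigma_{{}^g\omega}$. By \eqref{eq:res}, an element of $Q$ that carries some $\Sigma_\omega$ to some $\Sigma_{\omega'}$ lies in $AI$. Hence $\Sigma_\omega$ and $\Sigma_{\omega'}$ are conjugate under $Q$ exactly when $\omega$ and $\omega'$ are conjugate under $I$. The stabilizer of $\Sigma_\omega$ is $AJ_\omega$, where $J_\omega$ is the stabilizer of $\omega$ in $I$. Summing over representatives of the $I$-orbits in $\Omega$, we find
\[
\Ind_1^Q\Pi=\sum_\omega e_\omega[I:J_\omega]\Ind_A^Q\Sigma_\omega,
\qquad
\Ind_1^I\psi=\sum_\omega e_\omega[I:J_\omega]\Ind_B^I\omega.
\]
In each sum, different terms are orthogonal.

Fix $\omega$ and drop the subscripts. We identify $AJ/A$ with $J/B$. By the induction hypothesis for $E^A/F$ and Lemma~\ref{lem:clifford}(c), it suffices to prove that
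\[
\delta\coloneqq c_{J/B}(\omega)\,c_{AJ/A}(\Sigma)^{-1}
\]
is trivial. We may check this on one Sylow $p$-subgroup of $J/B$ for each prime $p$. By Lemma~\ref{lem:clifford}(d), choose an $AJ$-invariant linear character $\mu$ of $\Gamma_A$ with class $c_{AJ/A}(\Sigma)^{-1}$, and put $\omega'=\omega\otimes\Res_B\mu$. Then
\[
\Sigma\otimes\mu=\Res_A\sigma\ \text{ for some }\sigma\in\cA(AJ),
\qquad c_{J/B}(\omega')=\delta.
\]

\emph{Step 2: primes $p\neq q$.}
Let $P$ be a Sylow $p$-subgroup of $J$. It maps isomorphically onto a Sylow $p$-subgroup of $J/B$. Put $\psi'=\psi\Res_1\mu$. By \eqref{eq:res}, the $P$-invariant cuspidal representation $\Res_1\pi\otimes\psi'$ occurs exactly $e$ times in $\Res_1\sigma$, and $p\nmid e$. So it descends to $E^P$, by Corollary~\ref{cor:descent} for $E/E^{AJ}$. The same corollary for $E/E^I$ shows that $\Res_1\pi$ descends to $E^P$. Therefore $c_P(\psi')=1$.

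Now $\Res_1\det\omega'=(\psi')^e$. By Lemma~\ref{lem:clifford}(a) and (b), the pullback of $\delta^e$ to $P$ is $c_P(\psi')^e=1$. Since $p\nmid e$, the class $\delta$ is trivial on $P$.

\emph{Step 3: the prime $q$.}
Let $P/B$ be a Sylow $q$-subgroup of $J/B$. Then $AP$ is a $q$-group and $A\cap P=B$. Choose an $AJ$-invariant linear character $\nu$ of $\Gamma_A$ with class $\delta^{-1}$. The representation $\omega'\otimes\Res_B\nu$ has trivial class, so it extends to a representation $\widehat\omega$ of $\Gamma_P$, which is irreducible and scalar on $\Gamma_1$.

The representation $\Res_B\pi$ is cuspidal, because $\Res_1\pi$ is. By Corollary~\ref{cor:descent} for $E^B/E^I$, it equals $\Res_B\pi'$ for some $\pi'\in\cA(P)$. As $P$ is subnormal in $AP$, we may form $\Ind_P^{AP}(\pi'\otimes\widehat\omega)$, and Mackey's formula gives
\[
\Res_A\Ind_P^{AP}(\pi'\otimes\widehat\omega)
=\Ind_B^A(\Res_B\pi\otimes\omega'\otimes\Res_B\nu)
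=\Sigma\otimes\mu\nu.
\]
Thus $\Sigma\otimes\mu\nu$ descends to $E^{AP}$. So does $\Sigma\otimes\mu=\Res_A\sigma$, by Corollary~\ref{cor:descent} for $E^A/E^{AJ}$. Hence $c_{AP/A}(\nu)=1$, which says that $\delta$ is trivial on $P/B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Apply Theorem~\ref{thm:clifford} to $L/K$ and the trivial character of $L$. It gives
\[
\AI_{L/K}(1)=\sum_{\chi\in\Irr(G)}\chi(1)\,\pi_\chi
\]
with the $\pi_\chi$ distinct and cuspidal. The base change of the left side is $|G|\cdot1$, so $(\pi_\chi)_L$ is a multiple of $1$. By \eqref{eq:frob} this multiple is $\chi(1)$, so $\pi_\chi$ has rank $\chi(1)$. Conversely, \eqref{eq:frob} shows that every cuspidal representation whose base change is a multiple of $1$ occurs in $\AI_{L/K}(1)$. Finally, \eqref{eq:factor} is the identity $L(s,\tau_L)=L(s,\AI_{L/K}(1)\times\tau)$.
\end{proof}

For some characters the multiplicities already force reciprocity. For earlier examples in this spirit, see Lapid \cite{Lap}.

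\begin{corollary}\label{cor:central}
Let $G=\Gal(L/K)$ be solvable with center $Z$, and let $\chi\in\Irr(G)$ satisfy $\chi(1)^2=[G:Z]$. Then some cuspidal representation over $K$ has the same local parameters as $\chi$ at every place.
\end{corollary}

\begin{proof}
The central character $\lambda$ of $\chi$ induces to $\chi(1)\chi$. Theorem~\ref{thm:clifford} for $L^Z/K$ and Lemma~\ref{lem:clifford}(c) give $\AI_{L^Z/K}(\lambda)=\chi(1)\pi$ with $\pi$ cuspidal. Compare local parameters and cancel $\chi(1)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

To count distinct zeros, we bound from below the rank of a finite piece of Weil's quadratic form. This idea comes from \cite{AF}, where it is applied to the Riemann zeta function; the simple form of the rank inequality used here appears in \cite{WanB}.

\begin{lemma}\label{lem:distinct}
Let $\tau$ and $\pi$ be cuspidal representations over a number field, and suppose that every local parameter of $\pi$ has finite image. Then $L(s,\tau\times\pi)$ has $\gg T\log T$ distinct nontrivial zeros with $T/2\le\Im\rho\le3T$, for all large $T$.
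\end{lemma}

\begin{proof}
Let $d$ be the degree of this $L$-function over $\Q$, and write $-\frac{L'}{L}(s,\tau\times\pi)=\sum b(n)n^{-s}$. We first note that
\begin{equation}\label{eq:meansq}
\sum_{n\le X}\frac{|b(n)|^2}{n}\ll(\log X)^2\qquad(X\ge2).
\end{equation}
The ramified primes contribute $O(1)$, because the local exponents of $\tau$ are less than $\frac12$. At the other primes the Satake parameters of $\pi$ have modulus $1$. Their contribution is therefore $\ll\log X\cdot|\frac{L'}{L}(1+1/\log X,\tau\times\tilde\tau)|$, with the ramified factors omitted, and this is $\ll(\log X)^2$.

Let $0<\epsilon<1$, and put $\ell=\epsilon\log T$ and $X=e^\ell$. Fix a real even $\varphi\in C_c^\infty(-\frac12,\frac12)$ such that $h(z)=\int\varphi(x)e^{ixz}\,dx$ satisfies $\int_{\mathbb R}h^2=1$. Let $\mathcal J$ be the set of integers $j$ with $T\le2\pi j/\ell\le2T$, and put $h_j(z)=\sqrt\ell\,h(\ell z-2\pi j)$. Write the nontrivial zeros as $\frac12+i\gamma$ with $\gamma\in\C$. Define a matrix $S$ by
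\[
S_{jk}=\sum_{T/2\le\Re\gamma\le3T}h_j(\gamma)h_k(\gamma)\qquad(j,k\in\mathcal J),
\]
where zeros are repeated according to multiplicity. Each distinct zero contributes a matrix of rank at most $1$, so it suffices to show that $\rank S\gg T\log T$.

For $|\Im z|\le\frac12$ and any $C$ we have $h_j(z)\ll_C\sqrt\ell\,X^{1/4}(1+|\ell z-2\pi j|)^{-C}$. In the explicit formula \cite[\S5.5]{IK} for $h_jh_k$, we may therefore discard the poles, and also the zeros and the part of the integral outside $[T/2,3T]$. The Fourier transform of $h_jh_k$ is supported in $[-\ell,\ell]$, so we obtain
\[
S_{jk}=\int_{T/2}^{3T}h_j(t)h_k(t)w(t)\,dt+O(T^{-10}),
\qquad
w(t)=\frac d{2\pi}\log T+O(1)-\frac1\pi\Re\sum_{n\le X}\frac{b(n)}{n^{1/2+it}},
\]
with $w$ independent of $j$ and $k$. By \eqref{eq:meansq} and the mean value theorem for Dirichlet polynomials, the last sum has mean square $O(\ell^2)$ on $[T/2,3T]$. Also $\sum_jh_j(t)^2\ll\ell$ for real $t$. The Cauchy--Schwarz inequality gives
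\[
\tr S=\frac d{2\pi}|\mathcal J|\log T+O(T\ell^2)
\]
for large $T$, with an implied constant independent of $\epsilon$. Since $|\mathcal J|\sim T\ell/2\pi$, we can fix $\epsilon$ so small that $|\tr S|\gg T\ell\log T$.

Next, $\int|h_k|\ll\ell^{-1/2}$ and $\sum_k|h_k(t)|\ll\ell^{1/2}$. By Cauchy--Schwarz again, $\sum_k|\int gh_k|^2\ll\int|g|^2$ for every $g\in L^2(\mathbb R)$. Taking $g=h_jw$ on $[T/2,3T]$ and summing over $j$, we get
\[
\sum_{j,k}|S_{jk}|^2\ll1+\ell\int_{T/2}^{3T}w(t)^2\,dt\ll T\ell(\log T)^2.
\]
Every complex square matrix satisfies $|\tr S|^2\le\rank S\cdot\sum_{j,k}|S_{jk}|^2$. Hence $\rank S\gg T\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The identity \eqref{eq:factor} holds place by place, so it also holds for the completed functions. By Lemma~\ref{lem:RS}(c), no factor has a pole in $0<\Re s<1$. Thus each nontrivial zero of $L(s,\tau\times\pi_\chi)$ is a zero of $L(s,\tau_L)$ of order at least $\chi(1)$. The local parameters of $\pi_\chi$ become trivial over $L$, so they have finite image, and Lemma~\ref{lem:distinct} gives (a).

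By \cite[Theorem 5.8]{IK}, the number of nontrivial zeros of $L(s,\tau\times\pi_\chi)^{\chi(1)}$ with $|\Im\rho|\le T$, counted with multiplicity, is asymptotic to $\chi(1)^2n[K:\Q]\,T\log T/\pi$. Summing over $\chi(1)\ge m$ and comparing with the sum over all $\chi$ gives (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}

Let $\mathcal T_m$ be the class of finite groups $G$ such that, whenever $\Gal(L/K)\cong G$, the function $\zeta_L(s)$ has $\gg T\log T$ distinct nontrivial zeros of multiplicity at least $m$ up to height $T$. A \emph{section} of $G$ is a quotient $H/N$ of a subgroup $H$. The Aramata--Brauer theorem says that $\zeta_L(s)/\zeta_{L^N}(s)$ is entire. So, as in \cite[Lemma 4.2]{HKMS}, a group lies in $\mathcal T_m$ as soon as one of its sections does.

Let $b(G)$ be the largest degree of an irreducible character of a solvable section of $G$. By Theorem~\ref{thm:main}, $G\in\mathcal T_{b(G)}$. This settles Theorem~\ref{thm:general} for solvable groups, and the next two lemmas give the remaining case.

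\begin{lemma}\label{lem:five}
Every non-solvable group $G$ lies in $\mathcal T_5$ and has $b(G)\ge3$.
\end{lemma}

\begin{proof}
Passing to a section, we may assume that $G$ is a nonabelian simple group whose proper subgroups are solvable. By Thompson \cite[Corollary 1]{Tho}, $G$ is then $\PSL_3(3)$, or $\Sz(q)$ with $q\ge8$, or $\PSL_2(q)$ with $q\in\{4,7,8\}$ or $q\ge13$.

The group $\PSL_3(3)$ contains $\AGL_1(9)$, which has an irreducible character of degree $8$. The Borel subgroups of $\Sz(q)$ and $\PSL_2(q)$ are solvable Frobenius groups, with irreducible characters of degree $q-1$ and $(q-1)/\gcd(2,q-1)$ respectively. Thus $b(G)\ge6$ unless $G$ is $\PSL_2(4)$ or $\PSL_2(7)$.

Both of these groups contain $A_4$, so $b(G)\ge3$. In both, all involutions are conjugate and every element of order $3$ lies in a subgroup $S_3$. Let $\mu$ be a linear character of $A_4$ of order $3$, and let $\rho$ be a nontrivial zero of the Hecke $L$-function $L(s,\mu,L/L^{A_4})$. By Lemma~\ref{lem:distinct}, it is enough to show that $\ord_\rho\zeta_L\ge5$.

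Consider the Heilbronn character $\theta=\sum_\chi\ord_\rho L(s,\chi,L/K)\cdot\chi$. By \eqref{eq:artin} we have $\theta(1)=\ord_\rho\zeta_L$. By Frobenius reciprocity, $\langle\theta|_H,\lambda\rangle=\ord_\rho L(s,\lambda,L/L^H)$ for $H\le G$ and $\lambda\in\Irr(H)$. As $A_4$ and $S_3$ are monomial, $\theta$ restricts to a genuine character on each such subgroup. Every element of $A_4$ is conjugate in $G$ to its inverse, so $\theta|_{A_4}$ contains $\bar\mu$ as well as $\mu$.

Suppose that $\theta(1)\le4$. Then $\theta|_{A_4}$ has no constituent of degree $3$, so $\theta(t)=\theta(1)$ for every involution $t$. Since $S_3$ is generated by involutions, $\theta$ is constant on every subgroup $S_3$. It is therefore constant on $A_4$, which contradicts $\langle\theta|_{A_4},\mu\rangle>0$.
\end{proof}

\begin{lemma}
If a non-solvable group $G$ has an irreducible character of degree $m\ge6$, then $b(G)\ge m^{c/\log\log m}$ for an absolute constant $c>0$.
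\end{lemma}

\begin{proof}
We first claim that every nonabelian simple group $S$ satisfies
\begin{equation}\label{eq:simple}
\log|S|\ll\log b(S)\cdot\log\log b(S).
\end{equation}
We use the classification of finite simple groups. Since $b(S)\ge3$, finitely many groups may be ignored. The alternating group $A_d$ contains $A_4^{\lfloor d/4\rfloor}$, so $b(A_d)\ge3^{\lfloor d/4\rfloor}$, which suffices.

A group of Lie type of rank $r$ over $\F_q$ has order $q^{O(r^2)}$. It has a section $\PSL_2(q)$ or $\Sz(q)$, so $b(S)\ge(q-1)/2$, which suffices for bounded $r$. For large $r$ it has a section $\PSL_{3t}(q)$ with $t\gg r$. This contains the block unitriangular group with three diagonal blocks of size $t$. That group has an irreducible character of degree $q^{t^2}$, because the trace pairing on $t\times t$ matrices is nondegenerate. This proves \eqref{eq:simple}.

Now let $R$ be the largest solvable normal subgroup of $G$, and let $S_1\times\dots\times S_k$ be the socle of $G/R$. The group $G/R$ embeds in the automorphism group of its socle, and each $S_i$ is generated by two elements. Hence
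\[
m\le b(R)\,[G:R]\le b(G)\,k!\prod_i|S_i|^2.
\]
On the other hand, $3^k\le\prod_ib(S_i)\le b(G)$. With \eqref{eq:simple} this gives $\log m\ll\log b(G)\cdot\log\log b(G)$, and the lemma follows.
\end{proof}

\section{Conclusion and conjectures}

For solvable extensions, Theorem~\ref{thm:main} attains the expected multiplicities for all base-changed cuspidal $L$-functions. Theorem~\ref{thm:factor} stops short of the strong Artin conjecture. Outside special cases such as Corollary~\ref{cor:central}, we do not show that the bijection can be chosen with $L(s,\pi_\chi)=L(s,\chi,L/K)$.

For non-solvable groups our method does not reach the full \cite[Conjecture 6.2]{HKMS}, and an obstruction appears already at $m=6$. The group $\SL_2(\F_5)$ has exactly one irreducible character $\chi_6$ of degree greater than $5$. If $\chi_2$ is irreducible of degree $2$, then $\chi_6-\chi_2$ restricts to a genuine character of each maximal subgroup. So the regular character is a sum of virtual characters of degree at most $5$, all genuine on every proper subgroup. Positivity on subgroups alone therefore cannot force a zero of order $6$.

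Finally, Langlands reciprocity predicts that solvability is unnecessary in Theorem~\ref{thm:factor}. The following consequence of reciprocity can be stated without base change.

\begin{conjecture}
For every Galois extension $L/K$ of number fields with group $G$, there are distinct cuspidal representations $\pi_\chi$ of $\GL_{\chi(1)}(\A_K)$, indexed by $\chi\in\Irr(G)$, such that $\zeta_L(s)=\prod_\chi L(s,\pi_\chi)^{\chi(1)}$.
\end{conjecture}

\end{document}
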